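# Locate & Check Codes for Three, Four and Five Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study binary codes of length $n$ that correct $\delta$ worst-case deletions with zero error. Such codes need about $\delta\log n$ redundant bits. For $\delta\ge3$, the best efficient constructions use about $2\delta\log n$ bits, and the best existence result gives about $(2\delta-1)\log n$. We introduce Locate & Check (LC) codes. They correct three deletions with redundancy $(4+o(1))\log n$, four with $(6+o(1))\log n$, and five with $(8+o(1))\log n$. Encoding and decoding are deterministic and run in polynomial time. For every fixed $\delta$, we show that $\delta\log n+O(\log\log n)$ bits reduce the correction of $\delta$ deletions to the *detection* of $\delta$ short bursts of substitutions. We then solve this detection problem with $(\delta-2+o(1))\log n$ bits for $\delta=3,4,5$. We also give an application to file synchronization.

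## I. Introduction

A deletion removes a bit and leaves no mark of its position. Varshamov-Tenengolts codes [1] correct one deletion with about $\log n$ redundant bits, which is asymptotically optimal. For a fixed number $\delta$ of deletions, Levenshtein [2] showed that the least redundancy lies between $\delta\log n-O(1)$ and $2\delta\log n+O(1)$. Alon *et al.* [3] improved the upper bound by a $\log\log n$ term. Recently, En Gad [4] lowered its leading coefficient to $2\delta-1$ for $\delta\ge2$. These upper bounds are not constructive.

Efficient constructions have developed separately. Brakensiek *et al.* [5] obtained logarithmic redundancy for every fixed $\delta$, and syndrome compression [6] led to the coefficient $4\delta$. Guruswami and Håstad [7] reached $4\log n$ for two deletions. The coefficient $2\delta$ has now been reached for all $\delta$ [8]–[10].

Our starting point is the Guess & Check (GC) codes of Kas Hanna and El Rouayheb [11]. A GC decoder guesses which blocks were hit by deletions, treats them as erased, and tests the guess against the remaining parities. It fails when guesses leading to different messages pass the test. We choose the blocks in a way that lets the decoder determine the locations, so the remaining parities only have to check a few short windows.

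*Contributions:* (i) We construct efficient zero-error codes with redundancy $(2\delta-2+o(1))\log n$ for $\delta=3,4,5$. For three deletions, the coefficient drops to $4$ from $6$ (efficient) and $5$ (existential), against a lower bound of $3$. (ii) For every fixed $\delta$, we reduce deletion correction to an error detection problem in the Hamming metric. The main tool is a division into blocks of length $n^{o(1)}$ whose numbering survives deletions, at a cost of $O(\log\log n)$ bits. (iii) We construct the required error-detecting hashes.

We use several known ideas. Hashing content-defined blocks appears in [5], and strings with distinct substrings are used in [4]. Letting the choice of a hash seed carry message bits is the seed recycling of Bui *et al.* [8]. Our rounding step has the same purpose as low-diameter decompositions and stable rounding schemes [12]–[14], and its tree of short lists resembles Wagner's algorithm [15]. Our hashes use Behrend's sphere argument [16] and the quadratic check of Erdős and Turán [17]. Yekhanin [18] gives related recent work on codes of fixed Hamming distance.

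## II. Notation

The message has $k$ bits and the codeword has $n$ bits. Logarithms have base $2$, and $\ell=\lceil\log k\rceil$. The number $\delta$ is fixed, $k$ is sufficiently large, and implied constants may depend on $\delta$. *Efficient* means deterministic and polynomial time in $k$.

Let $d(\mathbf x,\mathbf y)$ be the least number of insertions and deletions that turn $\mathbf x$ into $\mathbf y$. A code of minimum distance greater than $2\delta$ corrects any $\delta$ insertions and deletions. Removing a common suffix does not change $d$. We also use two simple facts.

**(F1)** If $|\mathbf x|=|\mathbf x'|$ and $d(\mathbf x,\mathbf x')\le2\delta$, then their substrings on any common interval of positions are at distance at most $6\delta$. Indeed, an optimal alignment leaves at most $\delta$ bits of $\mathbf x$ unmatched and moves every other bit by at most $\delta$.

**(F2)** Strings $\mathbf a$ of length at most $B\le k$ have an efficient sketch $\theta(\mathbf a)$ of $O(\log B)$ bits that records $|\mathbf a|$ and separates distinct strings at distance at most $6\delta$. Following [6], let $\bar a$ be the integer with binary expansion $1\mathbf a$. Let $p$ be the least prime dividing none of the differences $\bar a-\bar a'$ with $0<d(\mathbf a,\mathbf a')\le6\delta$. These differences have $B^{O(1)}$ prime factors in total, so $p\le B^{O(1)}$. Take $\theta(\mathbf a)=(|\mathbf a|,p,\bar a\bmod p)$.

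## III. Main Result

**Theorem 1.** *Let $\delta\in\{3,4,5\}$. The LC code encodes every $k$-bit message and has the following properties:*

1. *Error correction: every pattern of at most $\delta$ insertions and deletions is corrected.*
2. *Redundancy: $n-k\le(2\delta-2)\log k+O\big((\log k)^{0.99}\big)$.*
3. *Complexity: construction, encoding and decoding are deterministic and take time polynomial in $k$.*

| $\delta$ | Lower bound [2] | Efficient [8]–[10] | Existential [4] | LC codes |
|---|---|---|---|---|
| 3 | 3 | 6 | 5 | **4** |
| 4 | 4 | 8 | 7 | **6** |
| 5 | 5 | 10 | 9 | **8** |

*Table I. Coefficient of $\log n$ in the redundancy.*

Theorem 1 follows by combining the next two theorems.

**Definition 1.** A function on $[q]^k$ is a *$\delta$-burst hash* if it separates any two distinct words whose differences lie in at most $\delta$ intervals of three consecutive coordinates.

**Theorem 2.** *For every fixed $\delta$ there is $q=q(k)$, with $\log q=O(\ell^{0.61})$, such that the following holds. An efficient $\delta$-burst hash on $[q]^k$ with $R\le\ell^3$ bits gives an efficient binary code that corrects $\delta$ insertions and deletions with redundancy at most $\delta\ell+R+O(\log\ell)$.*

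**Theorem 3.** *If $\delta\in\{3,4,5\}$ and $\log q=O(\ell^{0.61})$, there is an efficient $\delta$-burst hash on $[q]^k$ with $(\delta-2)\ell+O(\ell^{0.99})$ bits.*

**Remark 1 (Limitations).** We do not reach the lower bound $\delta\log n$, and we have not proved Theorem 3 for $\delta\ge6$. The results are asymptotic, and the constants are far too large for practical use.

## IV. Examples

**Example 1 (Locating).** Suppose a string is divided as
$$1011\,|\,0010\,|\,110\,|\,01101 .$$
Deleting its fifth bit may move a nearby cut, giving for instance
$$10\,|\,11010\,|\,110\,|\,01101 .$$
Two blocks have changed, but their total length fell by one. Hence exactly one length changes parity, here from $(0,0,1,1)$ to $(0,1,1,1)$. A deletion therefore acts as one bit flip on the vector of parities, and a binary BCH syndrome locates $\delta$ flips with about $\delta\log k$ bits.

This requires that a deletion never creates or destroys a cut, since that would renumber all later blocks. Section VI shows how to guarantee it.

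**Example 2 (Checking three changes).** Give each position a vector label, and check the sum of the labels weighted by the symbols. The changes $0\to1$, $1\to3$, $3\to0$ at labels $\beta_1,\beta_2,\beta_3$ escape this check only if $\beta_1+2\beta_2=3\beta_3$. This is impossible for distinct points of a sphere.

**Example 3 (Checking four changes).** The cycle $0\to2\to1\to3\to0$ gives $2\beta_1+2\beta_3=\beta_2+3\beta_4$, which a sphere does not exclude. Had the same symbols been numbered $0,1,2,3$ along the cycle, the sphere would have worked. Section VII packs all the numberings we may need into one check.

## V. Encoding and Decoding of LC Codes

A *move* on a sequence of blocks alters at most two adjacent blocks and changes their total length by exactly one. The encoder relies on the following claim.

**Claim 1 (Stable blocks).** *There are $T\le\ell^2$ and $b=O(\ell)$ such that the following holds for all $k/2\le m\le k$. Given $\mathbf u\in\{0,1\}^m$, seeds $s_1,\dots,s_T\in\{0,1\}^b$ are chosen in order. Let $\mathbf x$ be $\mathbf u$ plus a binary mask determined by $s_1$.*

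1. *An efficient test, depending on $\mathbf u$ and the earlier seeds, declares each seed good or bad. If the earlier seeds are good, at most a fraction $\ell^{-3}$ of the choices are bad.*
2. *From $\mathbf x$ and good seeds one efficiently computes a hint of $O(\log\ell)$ bits and a division of $\mathbf x$ into $k$ possibly empty blocks, each of length at most $2^{O(\ell^{0.61})}$.*
3. *If $\mathbf x,\mathbf x'$ have the same good seeds and the same hint, and $d(\mathbf x,\mathbf x')\le2\delta$, then at most $2\delta$ moves turn the blocks of $\mathbf x$ into those of $\mathbf x'$.*

Put $\Theta=\lceil(1-\ell^{-3})2^b\rceil$ and $m=k-\lfloor T\log\Theta\rfloor$. The encoder has four steps.

1) *Seeds.* Let $\mathbf u$ be the first $m$ message bits. Write the remaining bits as $T$ digits in base $\Theta$. The $i$th digit gives the rank of $s_i$ among its good choices. Compute $\mathbf x$, its hint and its blocks.

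2) *The locating part.* Form the vector of parities of the block lengths. Compute its syndrome in a binary BCH code of distance at least $2\delta+1$. This takes $\delta\ell+O(1)$ bits.

3) *The checking part.* Let $w_i$ be the sketch $\theta$ of block $i$. Then $\mathbf w\in[q]^k$ with $\log q=O(\ell^{0.61})$. Compute the $\delta$-burst hash of $\mathbf w$.

4) *Protecting the parities.* Let $\mathbf r$ list the seeds, hint, syndrome and hash in fields of fixed length. The codeword is $\mathbf x$, then $\mathbf r$, then $\theta(\mathbf r)$ with every bit repeated $3\delta+1$ times.

The decoder lists the $O(n^\delta)$ strings of length $n$ within distance $\delta$ of the received string. For each one, it reads $\mathbf x$ and the seeds, removes the mask, and tests and ranks the seeds in order. If this yields a message, it re-encodes the message and compares. It outputs the message whose codeword is on the list.

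There are only polynomially many choices for each seed, so both procedures are efficient.

## VI. Proof of Theorem 2

### A. Redundancy and distance

We have $T\log\Theta\ge Tb-1$, so the seeds add at most two redundant bits. Since $|\mathbf r|=O(\ell^3)$, its protection adds $O(\log\ell)$ bits. This gives the stated redundancy.

Take two codewords at distance at most $2\delta$. By (F1), each pair of repeated bits agrees, so $\theta(\mathbf r)=\theta(\mathbf r')$. Then (F1) and (F2) give $\mathbf r=\mathbf r'$. Removing the common suffix gives $d(\mathbf x,\mathbf x')\le2\delta$.

By Claim 1, at most $2\delta$ moves connect the two block sequences. Each move flips the length parity of exactly one block. The BCH syndromes agree, so the two parity vectors are equal. Thus every index is flipped an even number of times, and at most $\delta$ distinct indices are flipped. A move alters only its flipped block and a neighbor. Hence $\mathbf w$ and $\mathbf w'$ differ only inside $\delta$ intervals of length three.

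The burst hash now gives $\mathbf w=\mathbf w'$. Corresponding blocks have equal lengths and so occupy the same positions. By (F1) and (F2) they are equal. Therefore $\mathbf x=\mathbf x'$, and the two messages coincide.

It remains to prove Claim 1. We need a source of signs and a rounding procedure.

### B. Signs from short seeds

**Claim 2.** *There is an efficient family of functions $\chi_s$ from strings of length at most $k^6$ to $\{\pm1\}$, with seeds of $b=O(\ell)$ bits, such that for uniform $s$:*

1. *every nonempty product of at most $k$ distinct signs has expectation at most $k^{-6}$ in absolute value;*
2. *if $f$ is a $\pm1$ combination of $K\le k$ distinct multilinear monomials of degree one or two in the signs, then $\Pr(|f|>K^{0.501}+S_0)\le k^{-6}$, where $S_0=\ell^{4000}$.*

*Proof.* We use the powering construction of [19]. Let $b_0=C_0\ell$ for a large constant $C_0$. The seed consists of $\gamma\in GF(2^{b_0})$ and $\xi,\zeta\in GF(2^{2b_0})$. Given a string $a$, evaluate at $\gamma$ the polynomial with coefficient string $1a$, and read the result as an integer $e(a)\in[1,2^{b_0}]$. Put
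$$\chi_s(a)=(-1)^{\mathrm{Tr}(\zeta\xi^{e(a)})}.$$
For at most $k$ distinct strings, the integers $e(a)$ are distinct except with probability $k^82^{-b_0}$. If they are distinct, $\sum_a\xi^{e(a)}\ne0$ except with probability $2^{-b_0}$, and then the product of the signs is unbiased. So the bias is at most $\varepsilon=2k^82^{-b_0}$, which proves part 1.

Part 2 is trivial if $K\le S_0$. Otherwise let $r$ be the least even integer with $K^{r/2000}\ge2k^6$. Then $r\le\ell^2\le K^{1/2000}$ and $K^r\le k^{O(1)}$. Choose $C_0$ so that $\varepsilon K^r\le1$.

For independent signs, the hypercontractive inequality for degree two [20, Theorem 9.21] gives $\mathbb E f^r\le(r-1)^rK^{r/2}$. Using $\chi_s$ changes this moment by at most $\varepsilon K^r$. By Markov's inequality,
$$\Pr(|f|>K^{0.501})\le2r^rK^{-r/1000}\le2K^{-r/2000}\le k^{-6}.\qquad\blacksquare$$

By part 1, any $h=O(\ell)$ linearly independent parity conditions on at most $k$ signs hold together with probability at most $2^{-h}+k^{-6}$.

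### C. Stable rounding

Let $P=2^{3\ell}$. A *rounding* of $\mathbf v\in[0,1]^P$ is a vector $\mathbf z\in\{0,1\}^P$ with $z_i=v_i$ whenever $v_i\in\{0,1\}$. All our vectors have rational entries of polynomial bit length. Put
$$\eta=1/\lceil\ell^{0.4}\rceil,\qquad G=\lceil\ell^{0.45}\rceil,\qquad\Delta=G/\eta,\qquad\Lambda=2\Delta(1+\eta)^{3\ell}=2^{O(\ell^{0.6})}.$$

**Claim 3.** *Using $3\ell G+1$ seeds, tested as in Claim 1 but with input $\mathbf v$, one can efficiently compute a rounding of $\mathbf v$ and a hint of $O(\log\ell)$ bits. If $\mathbf v,\mathbf v'$ have the same good seeds and the same hint, and $\|\mathbf v-\mathbf v'\|_1\le1/\Lambda$, then their roundings are equal.*

*Proof.* Place the coordinates at the leaves of a complete binary tree. Each node gets a cost function $E$ on the binary assignments to its leaves, with values in $[0,\Delta]$ and minimum $0$. Its *list* consists of the assignments of cost less than $\Delta$. At leaf $i$, set
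$$E(0)=\Delta\max(0,2v_i-1),\qquad E(1)=\Delta\max(0,1-2v_i).$$

Each internal level has $G$ seeds. For an assignment $\mathbf z$ at that level, let $g(\mathbf z)\in\{0,\dots,G\}$ be the number of initial $+1$'s among the $G$ signs $\chi_s(\mathbf z)$. If the children have costs $E_1,E_2$, define
$$F(\mathbf z_1\mathbf z_2)=(1+\eta)\big(E_1(\mathbf z_1)+E_2(\mathbf z_2)\big)-g(\mathbf z_1\mathbf z_2),\qquad E=\min(\Delta,\,F-\min F).$$
Note that $\min F\le0$. If either child has cost $\Delta$, then $F\ge(1+\eta)\Delta-G=\Delta$. Hence the list of a node lies in the product of its children's lists. In particular, every vector on the root list is a rounding of $\mathbf v$.

*Step 1: The costs change slowly.* Write $\operatorname{osc}$ for maximum minus minimum, and use primes for the costs of $\mathbf v'$. The function $(F-\min F)-(F'-\min F')$ takes both a nonpositive and a nonnegative value. Capping the two terms at $\Delta$ only moves their difference toward zero. Therefore
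$$\operatorname{osc}(E-E')\le(1+\eta)\big(\operatorname{osc}(E_1-E_1')+\operatorname{osc}(E_2-E_2')\big).$$
At leaf $i$ the oscillation is $2\Delta|v_i-v_i'|$. Both root costs have minimum zero, so
$$\|E-E'\|_\infty\le\operatorname{osc}(E-E')\le\Lambda\|\mathbf v-\mathbf v'\|_1. \tag{1}$$

*Step 2: The lists are short.* Put $S_1=S_0+(2G)^3$ and $S=10(G+1)S_1$. We define good seeds, level by level, so that
$$\text{each list has at most }S2^u\text{ members of cost at most }u,\text{ for all }u\ge0. \tag{2}$$
This holds at the leaves. It implies that the lists have size at most $S2^\Delta=k^{o(1)}$, so they can be computed efficiently.

Assume (2) for the children of a node. Let $A(u,j)$ be the set of members of the product list with $(1+\eta)(E_1+E_2)\le u$ and $g\ge j$. Call the $j$th seed $s$ of the level good if, at every node of the level and for every real $u$,
$$\Big|\sum_{\mathbf z\in A(u,j-1)}\chi_s(\mathbf z)\Big|\le\frac{|A(u,j-1)|}{2G}+S_1 .$$
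These sets depend only on earlier seeds, and there are at most $Pk$ of them. By Claim 2, the fraction of bad seeds is $O(k^{-2})$. Iterating the condition over $j$ gives
$$2^{-j-1}|A(u,0)|-S_1\le|A(u,j)|\le2^{1-j}|A(u,0)|+2S_1. \tag{3}$$

Let $\mu=\min F$. We show that
$$|A(\mu+u,0)|\le4S_12^u\qquad(u\ge0). \tag{4}$$
If $u<G$, take $j=\lfloor u\rfloor+1$. A member of $A(\mu+u,j)$ would have $F<\mu$. So that set is empty, and (3) gives (4).

If $u\ge G$, use $\mu\le0$ and split according to $\lfloor E_1\rfloor$. By (2) for the children,
$$|A(\mu+u,0)|\le2(u+1)S^22^{u/(1+\eta)}\le2^u.$$
The last inequality holds because $\eta G$ has order $\ell^{0.05}$, while $\log S=O(\log\ell)$.

By (3) and (4), the number of list members with $E\le u$ is at most
$$\sum_{j=0}^G|A(\mu+u+j,j)|\le(G+1)(8S_12^u+2S_1)\le S2^u.$$
This proves (2).

*Step 3: The hint.* Output the first root assignment $\mathbf z$ of cost zero. Its hint consists of the signs $\chi_s(\mathbf z,j)$ for $1\le j\le\lceil\log(4S^2\ell^4)\rceil$, where $s$ is the last seed. Call $s$ good if the at most $2S$ root assignments of cost at most $1$ have distinct hints. The bad fraction is at most $2\ell^{-4}$.

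If $\|\mathbf v-\mathbf v'\|_1\le1/\Lambda$, then (1) shows that the output $\mathbf z'$ for $\mathbf v'$ has $E(\mathbf z')\le1$. Equal hints therefore force $\mathbf z=\mathbf z'$. $\blacksquare$

### D. Proof of Claim 1

We turn $\mathbf x$ into a path in a space of high dimension. Claim 3 then fixes a set of cubes through which this path, and the path of every nearby string, must pass. Each cube supplies one cut. Put
$$L=3\ell,\qquad W=2^{\lceil\ell^{0.61}\rceil},\qquad J=\lceil W^{0.01}\rceil,\qquad\rho=\lceil W^{0.4}\rceil .$$
Call $\mathbf y$ *nearby* if $d(\mathbf x,\mathbf y)\le2\delta$.

*Step 1: The mask.* Flip $u_i$ when $\chi_{s_1}(i)=-1$. Call $s_1$ good if all length-$L$ substrings of $\mathbf x$ are distinct. Equality of two such substrings imposes $L$ independent parity conditions, even if they overlap. So the bad fraction is $O(1/k)$.

*Step 2: The path.* For nearby $\mathbf y$ and $p\in I=\{1,\dots,m-2W\}$, define $\sigma_{\mathbf y}(p)\in\mathbb Z^J$ by
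$$\sigma_{\mathbf y}(p)_j=\sum_{i=p}^{p+W-1}\chi_{s_2}(j,\,y_i\cdots y_{i+L-1}).$$
Call $s_2$ good if, for all $p,p'\in I$,
$$\|\sigma_{\mathbf x}(p)-\sigma_{\mathbf x}(p')\|_\infty\le W^{0.36}\quad\text{when }|p-p'|\le W^{0.7}, \tag{5}$$
$$\|\sigma_{\mathbf x}(p)-\sigma_{\mathbf x}(p')\|_\infty\ge W^{0.5}\quad\text{when }|p-p'|\ge W. \tag{6}$$
In (5), each coordinate is a signed sum of at most $2W^{0.7}$ distinct signs. In (6), the squared Euclidean distance is $2JW+2f$, where $f$ has at most $2JW^2$ distinct quadratic monomials with coefficients $\pm1$. Also $(2JW^2)^{0.501}+S_0<JW/2$. Claim 2 and a union bound show that the bad fraction is at most $1/k$.

One insertion or deletion changes $O(L)$ terms of each sum. Hence, for nearby $\mathbf y$,
$$\|\sigma_{\mathbf y}(p)-\sigma_{\mathbf x}(p)\|_\infty=O(L)\qquad(p\in I). \tag{7}$$
Moreover, if $\mathbf y'$ is obtained by deleting bit $e$ of $\mathbf y$, then for indices in $I$,
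$$\sigma_{\mathbf y'}(p)=\sigma_{\mathbf y}(p)\ \ (p\le e-2W),\qquad\sigma_{\mathbf y'}(p)=\sigma_{\mathbf y}(p+1)\ \ (p\ge e). \tag{8}$$

*Step 3: Cubes and scores.* Take $J+1$ grids of half-open cubes of side $4(J+1)\rho$ in $\mathbb R^J$. Grid $j$ is shifted by $4j\rho$ in every coordinate, for $0\le j\le J$. The *depth* of a point in a cube is its $\ell_\infty$ distance from the complement of that cube.

Each coordinate of a point is at distance less than $2\rho$ from the walls of at most one grid. So every point has depth at least $2\rho$ in some cube.

Let $h$ be the greatest depth of a point of $\sigma_{\mathbf y}$ in a cube $Q$. The *score* $v_Q(\mathbf y)$ is $h/\rho-1$, truncated to $[0,1]$. We show that, for nearby $\mathbf y,\mathbf y'$ related by one deletion,
$$\sum_Q|v_Q(\mathbf y)-v_Q(\mathbf y')|\le W^{-0.08}. \tag{9}$$
By (8), the paths have the same points apart from those with index in $(e-2W,e]$ or the last index. These exceptional points lie in $O(W^{0.3})$ stretches of at most $W^{0.7}$ consecutive indices. By (5) and (7), each stretch has diameter less than $\rho$, so it gives a positive score to at most one cube per grid. Thus $O(JW^{0.3})$ scores change. By (7), each changes by $O(L/\rho)$. This proves (9).

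*Step 4: Fixing the cubes.* Use $3\ell$ signs $\chi_{s_3}(Q,j)$ to hash each cube to an index $\phi(Q)\in[P]$. Call $s_3$ good if $\phi$ is injective on the at most $(J+1)k$ cubes that meet $\sigma_{\mathbf x}$. The bad fraction is at most $k^{-1+o(1)}$.

Let $v_i(\mathbf x)$ be the largest score of a cube with hash $i$, or zero if there is none. Apply Claim 3 to $\mathbf v(\mathbf x)$. This defines the remaining seeds, the hint and a rounding $\mathbf z$. The total number of seeds is $3\ell G+4\le\ell^2$. Put
$$\mathcal Q(\mathbf x)=\{Q:\ v_Q(\mathbf x)>0,\ z_{\phi(Q)}=1\}.$$
This set contains every cube of score $1$.

Let $\mathbf x'$ be as in part 3 of Claim 1. By (9),
$$\|\mathbf v(\mathbf x)-\mathbf v(\mathbf x')\|_1\le2\delta W^{-0.08}\le1/\Lambda,$$
so both strings have the same rounding $\mathbf z$. If $Q\in\mathcal Q(\mathbf x)$, then $z_{\phi(Q)}=1$, so some $Q'\in\mathcal Q(\mathbf x')$ has the same hash. By (7), $Q'$ meets $\sigma_{\mathbf x}$, and injectivity gives $Q'=Q$. By symmetry, $\mathcal Q(\mathbf x)=\mathcal Q(\mathbf x')$.

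*Step 5: The blocks.* Write $\mathcal Q=\mathcal Q(\mathbf x)$. Each $Q\in\mathcal Q$ has an index $p_Q$ at which $\sigma_{\mathbf x}$ has depth greater than $\rho$. By (7), every nearby path visits $Q$ at $p_Q$. By (6) and (7), all its visits are at distance less than $W$ from $p_Q$. Let $c_{\mathbf y}(Q)$ be the first visit of $\sigma_{\mathbf y}$.

Sort the numbers $c_{\mathbf y}(Q)$ with multiplicity, and retain every $W^2$th one. Cut $\mathbf y$ just before each retained position, and append empty blocks to reach $k$ blocks. The number of cuts is the same for all nearby strings.

Every point $\sigma_{\mathbf x}(p)$ lies in a cube of score $1$, whose first visit is in $(p-W,p]$. Hence the blocks of $\mathbf x$ have length $O(W^3)$, which proves part 2.

Now let $\mathbf y,\mathbf y'$ be nearby, with $\mathbf y'$ obtained by deleting bit $e$ of $\mathbf y$. The cubes of $\mathcal Q$ fall into three groups.

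- If either first visit is at most $e-2W$, the two first visits are equal by (8).
- If $c_{\mathbf y}(Q)>e+W$ or $c_{\mathbf y'}(Q)\ge e+W$, then $p_Q\ge e+W$. All visits of both paths come after $e$, and (8) gives $c_{\mathbf y'}(Q)=c_{\mathbf y}(Q)-1$.
- The remaining cubes number at most $3W(J+1)<W^2$, and they occupy the same consecutive ranks in both sorted lists.

At most one retained cut belongs to the third group. Every other cut keeps its rank and its place in the content. So the deletion acts as one move. Applying this along a shortest sequence of insertions and deletions from $\mathbf x$ to $\mathbf x'$ proves part 3. This completes the proofs of Claim 1 and Theorem 2. $\blacksquare$

## VII. Proof of Theorem 3

### A. The hash

Index the coordinates of $\mathbf w$ by $i=11,\dots,k+10$. Put $H=\lceil\ell^{0.01}\rceil$ and $M=2^H$. Let $\nu(i)$ be the number of trailing zeros of $i$ in base $M$. The *letter* at $i$ is
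$$a_i=\big(w_i,\ i\bmod11,\ \nu(i),\nu(i-1),\dots,\nu(i-9)\big).$$
Letters belong to a set $\Omega$ with $\log|\Omega|=O(\ell^{0.61})$.

*Weights.* Let $C$ be an absolute constant, fixed below. Choose $O(\log|\Omega|)$ maps
$$(f_s^{(1)},f_s^{(2)},f_s^{(3)}):\Omega\to\{-C,\dots,C\}^3$$
such that every assignment of triples to at most $30$ letters is realized by some $s$. A random map realizes, in expectation, a constant fraction of the assignments still missing. So the method of conditional expectations builds this family in time $|\Omega|^{O(1)}$.

Let $K$ be least such that the family has at most $K^4$ members. Give the members distinct exponents
$$\mathbf t_s=(\mathbf g_s,\|\mathbf g_s\|_2^2)\in\mathbb Z^5,\qquad\mathbf g_s\in\{0,\dots,K-1\}^4.$$
Among these exponents, $\mathbf t_s$ is the unique maximizer of the linear form $\lambda_s(\mathbf g,t)=2\langle\mathbf g_s,\mathbf g\rangle-t$. With five variables $\mathbf Z$, define
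$$\omega_c(a)=\sum_sf_s^{(c)}(a)\,\mathbf Z^{\mathbf t_s}\qquad(c=1,2,3).$$

*Labels.* Let $\mathcal B$ be the set of integer points of $[0,HK)^4\times[0,4HK^2)$. Then $|\mathcal B|=4H^5K^6=O(\ell^{0.965})$. Put $D=\lceil(\ell+1)/(H|\mathcal B|)\rceil$.

Write each $i<2^{\ell+1}$ with $D|\mathcal B|$ digits in base $M$, and group them into vectors $\alpha_{i,\mathbf b}\in\{0,\dots,M-1\}^D$ for $\mathbf b\in\mathcal B$. With one more variable $Y$, the *label* of $i$ is
$$\alpha_i=Y^D+\sum_{\mathbf b\in\mathcal B}\sum_{j=0}^{D-1}(\alpha_{i,\mathbf b})_j\,\mathbf Z^{\mathbf b}Y^j .$$
The difference $\alpha_i-\alpha_{i-1}$ depends only on $\nu(i)$. The *tag* of $i$ is the list of squared norms $\|\alpha_{i,\mathbf b}\|_2^2$. It has $O(\ell^{0.975})$ bits.

*The field.* Take a prime $p$ with $30CM<p\le60CM$, and regard all polynomials as elements of $GF(p)[\mathbf Z,Y]$. Let $U$ be the span of the monomials with $Y$-degree at most $D$ and $\mathbf Z$-exponent in
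$$[0,(H+2)K)^4\times[0,4(H+2)K^2).$$
Substitute powers of a variable $X$, in mixed radix, so that these monomials become $1,X,\dots,X^{\dim U-1}$. Then reduce modulo an irreducible polynomial of degree $\dim U$. This defines a ring homomorphism $\psi$ to a field $\mathbb F$, and $\psi$ is injective on $U$. We have
$$\log|\mathbb F|=(D+1)|\mathcal B|(1+2/H)^5\log p=\ell+O(\ell^{0.99}).$$
In particular, the field can be found efficiently by exhaustive search.

*The checks.* The hash contains the first $\delta-2$ of
$$h_1=\psi\Big(\sum_i\omega_1(a_i)\alpha_i\Big),\qquad h_2=\psi\Big(\sum_i\omega_2(a_i)\alpha_i^2\Big),\qquad h_3=\psi\Big(\sum_i\omega_3(a_i)\alpha_i\Big).$$

It also contains a short check. There are $11$ ways to partition the integers into *frames* of $11$ consecutive indices. The label and tag of a frame are those of its first index. For each partition, count the coordinates according to the pair (tag of the frame, letter). Store $30$ Reed-Solomon syndrome symbols of this count vector, over a prime field whose size exceeds both $30$ and the length of the vector. These symbols detect any nonzero integer change of $\ell_1$ norm at most $30$, and they take $O(\ell^{0.975})$ bits.

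The hash is efficient and has the stated length.

### B. Consequences of a collision

Suppose $\mathbf w\ne\mathbf w'$ have the same hash and differ only in $\delta\le5$ intervals of length three. Each interval is split by two of the $11$ partitions, so some partition splits none. In that partition the words differ in $r\le\delta$ frames, with distinct labels $\beta_1,\dots,\beta_r$.

Let $\mathbf e_j\in\{0,\pm1\}^\Omega$ be the indicator of the letters of $\mathbf w$ in frame $j$, minus the same indicator for $\mathbf w'$. Each $\mathbf e_j$ is nonzero, and $\sum_j\|\mathbf e_j\|_1\le30$. Group the frames into *classes* by their tags. The short check gives
$$\sum_{j\text{ in a class}}\mathbf e_j=0\qquad\text{for every class.} \tag{10}$$

We extend functions on $\Omega$ linearly to these vectors, and call an integer-valued one a *functional*. Up to renaming letters, there are finitely many possibilities for $\mathbf e_1,\dots,\mathbf e_r$. We fix $C$ so that all functionals chosen below take values in $[-C,C]$ on the letters involved.

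For a coordinate $i$ in frame $j$ we have $\alpha_i=\beta_j+\epsilon(a_i)$. For our fixed partition, the offset $\epsilon$ depends only on the letter, and its $Y$-degree is less than $D$. By (10), the offsets cancel in the linear checks. Since $\psi$ is injective on $U$, we obtain the polynomial identities
$$\sum_{j=1}^r\omega_c(\mathbf e_j)\beta_j=0\qquad\text{for }c=1,\text{ and also for }c=3\text{ when }\delta=5. \tag{11}$$

For a functional $f$, consider the equation
$$\sum_{j=1}^rf(\mathbf e_j)\,\xi_j=0 \tag{12}$$
in real vectors $\xi_j$ that have equal Euclidean norms within each class.

**Definition 2.** A functional $f$ is *convex* if exactly one value $f(\mathbf e_j)$ is positive. It is *full* if it is convex and no value $f(\mathbf e_j)$ is zero. A set of functionals is *decisive* if (12) for its members implies (12) for all functionals.

If $f$ is convex, (10) puts all indices with $f(\mathbf e_j)\ne0$ in one class. Equation (12) then writes one point of a sphere as a convex combination of points of the same sphere. So all $\xi_j$ with $f(\mathbf e_j)\ne0$ are equal. In particular, a full functional is decisive by itself.

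**Claim 4.** *A collision is impossible if a full functional exists. When $\delta=5$, it is also impossible if there are a convex functional and a decisive pair.*

*Proof.* Choose $s$ so that $f_s^{(1)}$ is the full functional, or $(f_s^{(1)},f_s^{(3)})$ is the decisive pair, on the letters involved. Call $\mathbf b\in\mathcal B$ *settled* if the digit vectors $\xi_j=\beta_{j,\mathbf b}$ satisfy (12) for every functional.

Suppose some index is not settled, and take such a $\mathbf b$ with $\lambda_s(\mathbf b)$ as large as possible. Reading the coefficients of $\mathbf Z^{\mathbf b+\mathbf t_s}Y^0,\dots,\mathbf Z^{\mathbf b+\mathbf t_s}Y^{D-1}$ in (11) gives
$$\sum_{s'}\sum_jf_{s'}^{(c)}(\mathbf e_j)\,\beta_{j,\,\mathbf b+\mathbf t_s-\mathbf t_{s'}}\equiv0\pmod p .$$
For $s'\ne s$, the index $\mathbf b+\mathbf t_s-\mathbf t_{s'}$ has a larger value of $\lambda_s$. It is therefore settled or outside $\mathcal B$, and it contributes zero. The remaining sum has entries of size at most $30CM<p$, so it vanishes over the integers. Decisiveness now shows that $\mathbf b$ is settled, a contradiction.

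Thus every index is settled. A convex functional has at least two nonzero values, and it forces the corresponding labels to agree at every $\mathbf b$. But the labels are distinct. $\blacksquare$

### C. The cases

*Case 1: $r\le3$.* By (10), $r\ne1$. Take a functional that is nonzero on every $\mathbf e_j$. Its two or three values sum to zero, so it or its negative is full. Claim 4 applies. This proves the theorem for $\delta=3$.

*Case 2: $r=4$.* Here $\delta\ge4$, so $h_2$ is available. We may assume that no functional is full. Then every functional with no zero value has exactly two positive values.

Take a functional that vanishes precisely on those $\mathbf e_j$ parallel to $\mathbf e_1$, and perturb it in two opposite directions. The number of positive values must stay the same. Parallel vectors with entries in $\{0,\pm1\}$ are equal up to sign, so $-\mathbf e_1$ occurs as often as $\mathbf e_1$. After renumbering,
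$$\mathbf e_1=-\mathbf e_2=\mathbf e,\qquad\mathbf e_3=-\mathbf e_4=\mathbf e'.$$
Put $A=\omega_1(\mathbf e)$, $B=\omega_2(\mathbf e)$ and $N=\sum_a\mathbf e(a)\omega_2(a)\epsilon(a)$. Define $A',B',N'$ in the same way from $\mathbf e'$. By the choice of the family, $A,B,A',B'$ are nonzero. The two checks give, after applying $\psi$,
$$A(\beta_1-\beta_2)+A'(\beta_3-\beta_4)=0,$$
$$\big(B(\beta_1+\beta_2)+2N\big)(\beta_1-\beta_2)+\big(B'(\beta_3+\beta_4)+2N'\big)(\beta_3-\beta_4)=0 .$$
Since $\psi(\beta_1-\beta_2)\ne0$, the determinant of this system vanishes:
$$A'\big(B(\beta_1+\beta_2)+2N\big)=A\big(B'(\beta_3+\beta_4)+2N'\big). \tag{13}$$
Both sides lie in $U$, so (13) is a polynomial identity. Its coefficient of $Y^D$ gives $A'B=AB'$.

If $\mathbf e'\ne\pm\mathbf e$, the two vectors are independent. Choose $s$ with
$$f_s^{(1)}(\mathbf e')f_s^{(2)}(\mathbf e)-f_s^{(1)}(\mathbf e)f_s^{(2)}(\mathbf e')\ne0.$$
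This bounded integer is nonzero modulo $p$. It is also the coefficient of $\mathbf Z^{2\mathbf t_s}$ in $A'B-AB'$, a contradiction.

Otherwise, exchange frames $3$ and $4$ if needed so that $\mathbf e'=\mathbf e$. Then (11) gives $\beta_1-\beta_2=\beta_4-\beta_3$, and (13) gives $\beta_1+\beta_2=\beta_3+\beta_4$. Hence $\beta_1=\beta_4$, a contradiction. This proves the theorem for $\delta=4$.

*Case 3: $r=5$.* Here $\delta=5$. Let $V=\{\mathbf c\in\mathbb Q^5:\sum_jc_j\mathbf e_j=0\}$, which contains the all-ones vector $\mathbf 1$. Up to positive scaling, the value vectors $(f(\mathbf e_j))_j$ are exactly the vectors of $V^\perp$. We distinguish cases by the rank of the $\mathbf e_j$.

- *Rank 4.* The values $(4,-1,-1,-1,-1)$ give a full functional.
- *Rank 3.* Here $V$ is spanned by $\mathbf 1$ and a nonconstant vector $\mathbf c$. If $\mathbf c$ takes at least three values, one entry is a convex combination of the other four with positive weights. This gives a full functional. If $\mathbf c$ takes two values, the $\mathbf e_j$ sum to zero on each level set, so the level sets have sizes $3$ and $2$. After renumbering, $(2,-1,-1,0,0)$ and $(0,0,0,1,-1)$ are the values of two convex functionals. Together they force $\xi_j$ to be constant on each level set, so they form a decisive pair.
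- *Rank 2.* Two functionals spanning $V^\perp$ form a decisive pair. Some projection onto two coordinates is injective on the span of the $\mathbf e_j$, and the nonzero points of $\{0,\pm1\}^2$ lie on four lines through the origin. So two of the five vectors are parallel. A functional that vanishes on them, but not on all five, has two or three nonzero values summing to zero. It or its negative is convex.
- *Rank 1.* This cannot occur, since five vectors equal to $\pm\mathbf e_1$ do not sum to zero.

Claim 4 excludes each of the first three cases. This proves Theorem 3, and with it Theorem 1. $\blacksquare$

## VIII. Application to File Synchronization

Consider the setting that motivates [11]. One node holds a file $\mathbf x$ of $k$ bits, and another holds a copy affected by at most $\delta\in\{3,4,5\}$ insertions and deletions. Suppose the length-$3\ell$ substrings of $\mathbf x$ are distinct, as they are for all but a fraction $1/k$ of files. Then no mask is needed.

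Let the nodes share uniformly random seeds $s_2,\dots,s_T$. All of them are good with probability at least $1-1/\ell$, and the sender can test this. If they are good, the sender transmits the hint, the BCH syndrome and the burst hash. This is one message of $(2\delta-2+o(1))\log k$ bits.

The receiver lists the $k$-bit strings within distance $\delta$ of its copy. It keeps those that have distinct substrings, pass the seed tests and produce the same message. By the argument of Section VI-A, only $\mathbf x$ remains. The receiver never outputs a wrong file, even if the errors were chosen with knowledge of both the file and the seeds.

## References

[1] R. R. Varshamov and G. M. Tenengolts, "Codes which correct single asymmetric errors," *Automation and Remote Control*, 1965.

[2] V. I. Levenshtein, "Binary codes capable of correcting deletions, insertions, and reversals," *Soviet Physics Doklady*, 1966.

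[3] N. Alon, G. Bourla, B. Graham, X. He, and N. Kravitz, "Logarithmically larger deletion codes of all distances," *IEEE Trans. Inf. Theory*, 2024.

[4] E. En Gad, "Polynomially larger deletion codes by linear hashing of substring counts," arXiv:2609.19493, 2026.

[5] J. Brakensiek, V. Guruswami, and S. Zbarsky, "Efficient low-redundancy codes for correcting multiple deletions," *IEEE Trans. Inf. Theory*, 2018.

[6] J. Sima, R. Gabrys, and J. Bruck, "Syndrome compression for optimal redundancy codes," *Proc. ISIT*, 2020.

[7] V. Guruswami and J. Håstad, "Explicit two-deletion codes with redundancy matching the existential bound," arXiv:2007.10592, 2020.

[8] Q. D. Bui, M. Hagiwara, V. K. Vu, and S. Wang, "Seed recycling: Explicit codes for mixed synchronization errors matching the leading term of the Gilbert–Varshamov bound," arXiv:2610.15631, 2026.

[9] R. Gabrys, S. Singhvi, and E. Yaakobi, "Making every edit count: Efficient binary edit correction at the Gilbert–Varshamov bound," arXiv:2611.04023, 2026.

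[10] H. Xie and Z. Chen, "Explicit edit codes via multicoloring," arXiv:2611.16835, 2026.

[11] S. Kas Hanna and S. El Rouayheb, "Guess & Check codes for deletions and synchronization," arXiv:1702.04466, 2017.

[12] N. Linial and M. Saks, "Low diameter graph decompositions," *Combinatorica*, 1993.

[13] G. Kindler, R. O'Donnell, A. Rao, and A. Wigderson, "Spherical cubes and rounding in high dimensions," *Proc. FOCS*, 2008.

[14] J. Vander Woude, P. Dixon, A. Pavan, J. Radcliffe, and N. V. Vinodchandran, "Geometry of rounding," arXiv:2211.02694, 2022.

[15] D. Wagner, "A generalized birthday problem," *Proc. CRYPTO*, 2002.

[16] F. A. Behrend, "On sets of integers which contain no three terms in arithmetical progression," *Proc. Natl. Acad. Sci. USA*, 1946.

[17] P. Erdős and P. Turán, "On a problem of Sidon in additive number theory, and on some related problems," *J. London Math. Soc.*, 1941.

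[18] S. Yekhanin, "Nonlinear fixed-distance codes via real lifts of moment configurations," arXiv:2610.19960, 2026.

[19] N. Alon, O. Goldreich, J. Håstad, and R. Peralta, "Simple constructions of almost $k$-wise independent random variables," *Random Structures & Algorithms*, 1992.

[20] R. O'Donnell, *Analysis of Boolean Functions*. Cambridge University Press, 2014.
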